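\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newcommand{\pf}{\noindent{\sl Proof}\ }
\newcommand{\fin}{\ $\diamondsuit$\par}
\newcommand{\GL}{{\rm GL}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\begin{document}
\title{On the central values of $\GL(3)$ $L$-functions in cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Fix a finite non-empty set $P$ of primes, and consider the primitive Dirichlet characters whose conductors have all their prime factors in $P.$ The group ${\rm Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts on them through their values. By an {\sl orbit} we mean an orbit $\cO$ for this action, and we write $f(\cO)$ for the conductor of its elements. For instance, if $P=\{p\},$ the faithful characters of a layer of the cyclotomic $\mathbb Z_p$-extension of $\mathbb Q$ form an orbit. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_m(\mathbb A_{\mathbb Q}),$ and let $L(s,\pi)=\sum a(k)k^{-s}$ be its $L$-function, with central point $s=1/2.$ In 1984, Rohrlich \cite{ROH} showed that if $\pi$ comes from a newform of weight two, then:
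$$\frac{1}{|\cO|}\sum_{\chi\in\cO}L(1/2,\pi\otimes\chi)\longrightarrow 1\quad{\rm as}\quad f(\cO)\rightarrow\infty.$$
This is the source of his non-vanishing theorem in cyclotomic towers.

Much less is known for $m\geq 3.$ If $\pi$ is tempered, Barthel and Ramakrishnan \cite{BAR} found infinitely many non-vanishing twists at any point $s$ such that:
$${\rm Re}(s)>\frac{m-1}{m+1},$$
and Nastasescu \cite{NAS} obtained the same range with characters of $p$-power order and conductor. For $m=3,$ this range stops just short of the critical line. The central point was reached by Luo \cite{LUO} for $m=3,$ and by Radziwi\l\l\ and Yang \cite{RAD} for $m=4.$ Their moduli have varying prime factors, so their results do not apply to a fixed tower. As far as we know, for $m=3$ it has remained open whether $L(1/2,\pi\otimes\chi)\not=0$ for infinitely many $\chi$ in the cyclotomic $\mathbb Z_p$-extension, even when $\pi$ is the symmetric square of an elliptic curve.

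We answer this question for every $\pi$ that is tempered at the finite places. For $m=3$ and any real $t,$ we prove (Theorem \ref{main}):
$$\frac{1}{|\cO|}\sum_{\chi\in\cO}L(1/2+it,\pi\otimes\chi)=1+O\left(\Big(\frac{\log\log f(\cO)}{\log f(\cO)}\Big)^{1/4}\right).$$
There is no condition on $P$ or on the level of $\pi.$ The result is unconditional for the symmetric square of any holomorphic newform of weight at least two without complex multiplication. For general $m,$ we reach the line ${\rm Re}(s)=(m-1)/(m+1).$

Three limitations should be noted. Temperedness is essential to the proof, so Maass forms are covered only under the Ramanujan conjecture. We do not reach the central point for $m\geq4.$ Finally, Rohrlich passes from one character of an orbit to all of them by Shimura's algebraicity theorem. No such theorem is available at the central point for $m=3,$ and we obtain only $f(\cO)^{1/2-\epsilon}$ non-vanishing twists in each large orbit (Theorem \ref{count}).

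As in \cite{ROH} and \cite{BAR}, we average an unbalanced approximate functional equation. On the line ${\rm Re}(s)=(m-1)/(m+1),$ both of its halves are bounded if one takes absolute values without losing any logarithm, which Shiu's theorem \cite{SHI} allows. Any cancellation in the dual half is therefore enough. We show that distinct dilates of the averaged root number are almost orthogonal, and we then use the multiplicativity of $a(k).$ The principle behind this last step is due to Daboussi and K\'atai \cite{KAT} (see also \cite{BSZ}), and we implement it with Ramar\'e's weights. Jiang and L\"u \cite{JIA} have applied this principle to automorphic coefficients twisted by trace functions.

\section{Notations}

We set $e(x)=e^{2\pi ix},$ and $\|x\|$ is the distance from $x$ to $\mathbb Z.$ The letter $\ell$ denotes a prime, and $d_m$ is the $m$-fold divisor function. In a congruence, $\bar k$ is the inverse of $k.$ For a character $\chi$ modulo $q,$ we set $\tau(\chi)=\sum_{x\bmod q}\chi(x)e(x/q).$

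Throughout the paper, we fix:\par
\noindent - an integer $m\geq3,$ and $\sigma_0=(m-1)/(m+1),$\par
\noindent - a unitary cuspidal automorphic representation $\pi$ of $\GL_m(\mathbb A_{\mathbb Q}),$ tempered at every finite place,\par
\noindent - a complex number $s=\sigma+it$ with $\sigma_0\leq\sigma<1,$\par
\noindent - an integer $r\geq1$ with no prime factor in $P,$\par
\noindent - an even integer $w\geq 2$ divisible by every prime of $P.$\par
\noindent Implied constants may depend on these data and on $P.$ The coefficients $a(k)$ are multiplicative, and temperedness gives $|a(k)|\leq d_m(k).$

If all the prime factors of $M$ lie in $P,$ then for all $d\geq1$ and all $y:$
\begin{equation}\label{roots}
\#\{x\in(\mathbb Z/M\mathbb Z)^*\mid x^d\equiv y\}\leq(2d)^{|P|}.
\end{equation}

Let $\omega_\pi$ be the central character of $\pi.$ Let $\omega$ be the Dirichlet character, with conductor composed of primes of $P,$ such that $\omega_\pi\omega^{-1}$ is unramified at $P.$ By the stability theorem of Jacquet and Shalika \cite{JS2}, there is an integer $n_0$ with the following property. If $p\in P$ and $\nu$ is a character of $\mathbb Q_p^*$ of conductor exponent at least $n_0,$ then $\pi_p\otimes\nu$ and its contragredient have trivial $L$-factors, and:
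\begin{equation}\label{stab}
\varepsilon(z,\pi_p\otimes\nu)=\varepsilon(z,\omega_{\pi,p}\nu)\,\varepsilon(z,\nu)^{m-1},
\end{equation}
the additive character being the standard one. We take $n_0\geq2,$ and at least twice as large as every exponent in the conductor of $\omega.$

We call $q$ {\sl admissible} if $q=\prod_{p\in P}p^{n_p}$ with all $n_p\geq n_0.$ We then set:
$$q_1=\prod_{p\in P}p^{\lfloor n_p/2\rfloor},\qquad q_2=\frac{q}{q_1},\qquad\eta=\Big(\frac{\log\log q}{\log q}\Big)^{1/2}.$$
Thus $q_1$ divides $q_2,$ both are $\asymp q^{1/2},$ the conductor of $\omega$ divides $q_1,$ and $\varphi(q)\asymp q.$ We always assume that $q$ is sufficiently large. A {\sl packet} modulo $q$ is a set:
$$\cF=\{\chi_0\xi^w\mid\xi\ {\rm a\ character\ modulo}\ q\},$$
where $\chi_0$ is primitive modulo $q.$ Each $\xi^w$ is even and is trivial on the subgroups $1+(q/p)\mathbb Z,$ $p\in P,$ of $(\mathbb Z/q\mathbb Z)^*.$ So the elements of $\cF$ are primitive and have the same parity. By (\ref{roots}), $|\cF|\asymp q.$

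Let $\chi\in\cF.$ Then $L(z,\pi\otimes\chi)=\sum a(k)\chi(k)k^{-z}$ for ${\rm Re}(z)>1.$ This function is entire and has polynomial growth in vertical strips. It satisfies \cite{GOD}:
\begin{equation}\label{fe}
L(z,\pi\otimes\chi)=W(\chi)\,Q^{1/2-z}\,G(z)\,L(1-z,\tilde\pi\otimes\bar\chi),\qquad Q=Nq^m.
\end{equation}
Here $N$ is the prime-to-$P$ part of the conductor of $\pi,$ $|W(\chi)|=1,$ and the coefficients of the contragredient $\tilde\pi$ are the $\overline{a(k)}.$ The quotient of gamma factors $G(z)$ depends only on $\pi$ and $\chi(-1).$ In the half-plane ${\rm Re}(z)<1/2,$ it is holomorphic \cite{JS1} and has polynomial growth in vertical strips.

\section{Root numbers}

Let $q$ be admissible and let $\cF$ be a packet modulo $q.$ Since $q$ divides $q_2^2,$ the map $x\mapsto1+q_2x$ is a homomorphism from $\mathbb Z/q_1\mathbb Z$ to $(\mathbb Z/q\mathbb Z)^*.$ Thus, for each character $\chi$ modulo $q,$ there is a unique class $c_\chi$ modulo $q_1$ such that:
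$$\forall x\in\mathbb Z,\quad\chi(1+q_2x)=e(c_\chi x/q_1).$$
If $\chi$ is primitive, then $c_\chi$ is invertible. If $\xi$ is a character modulo $q_1,$ then $c_{\chi\xi}=c_\chi.$

\begin{Lemma}\label{twist}
Let $\chi\in\cF$ and let $\xi$ be an even character modulo $q_1.$ Then:
$$W(\chi\xi)=\xi(Nc_\chi^m)\,W(\chi).$$
\end{Lemma}
\pf We first recall a classical property of Gauss sums. Let $\psi$ be a character modulo $q.$ In the sum $\tau(\psi)=\sum_y\psi(y)e(y/q),$ replace $y$ by $y(1+q_2x)$ and average over $x$ modulo $q_1.$ The term of index $y$ is multiplied by the average of $e((c_\psi+y)x/q_1),$ so:
$$\tau(\psi)=\sum_{y\bmod q,\ y\equiv-c_\psi\ ({\rm mod}\ q_1)}\psi(y)e(y/q).$$
Applying this to $\psi$ and to $\psi\xi,$ we get $\tau(\psi\xi)=\xi(c_\psi)\tau(\psi).$

Now we compute $W(\chi)$ place by place. The archimedean factor depends only on $\chi(-1).$ At the primes outside $P,$ the character $\chi$ is unramified, and twisting by it multiplies the product of the local root numbers by $\chi(N).$ At the primes of $P,$ we use (\ref{stab}). Replacing $\omega_\pi$ by $\omega$ there is an unramified twist, which contributes a factor that depends on $\chi$ only through $q.$ Therefore, for every primitive $\chi$ modulo $q:$
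$$W(\chi)=W_0\,\chi(N)\,\tau(\chi\omega)\,\tau(\chi)^{m-1}q^{-m/2},$$
where $W_0$ depends only on $\pi,$ $q$ and $\chi(-1).$ It remains to take $\psi=\chi$ and $\psi=\chi\omega$ above, and to note that $c_{\chi\omega}=c_\chi.$\fin

For $k\in\mathbb Z,$ we set:
$$K(k)=\frac{q^{1/2}}{|\cF|}\sum_{\chi\in\cF}W(\chi)\bar\chi(k).$$
This vanishes unless $k$ is prime to $q.$

\begin{Proposition}\label{dilates}
${}$\par
\noindent i) $K(k)\ll1$ for all $k.$\par
\noindent ii) Let $v,v'$ be distinct positive integers prime to $q,$ and suppose that $B=\max(v,v')^w$ is less than $q_1.$ Then, uniformly in $x,$ $v$ and $v':$
$$\sum_{1\leq k\leq x}K(vk)\overline{K(v'k)}\ll B\,q^{1/2}\log q.$$
\end{Proposition}
\pf Write $K=\sum_cK_c,$ where $c$ runs through $(\mathbb Z/q_1\mathbb Z)^*$ and $K_c$ is the contribution of the characters $\chi\in\cF$ with $c_\chi=c.$ Two such characters differ by a character modulo $q_2.$ Hence:
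\begin{equation}\label{Kc}
|K_c(k)|\leq q^{1/2}q_2/|\cF|\ll1.
\end{equation}
Let $\xi$ be a character modulo $q_1.$ Multiplication by $\xi^w$ permutes the characters that occur in $K_c.$ For $k$ prime to $q,$ Lemma \ref{twist} then gives $K_c(k)=\xi^w(Nc^m\bar k)K_c(k).$ As $\xi$ is arbitrary:
\begin{equation}\label{support}
K_c(k)\not=0\ \Longrightarrow\ (Nc^m)^w\equiv k^w\pmod{q_1}.
\end{equation}
By (\ref{roots}), for a given $k$ only $O(1)$ values of $c$ contribute. This proves i).

For ii), write $k=k_0+q_2j,$ with $1\leq k_0\leq q_2$ and $k_0$ prime to $q.$ We have $vk\equiv vk_0(1+q_2\bar k_0j)\pmod q,$ and likewise for $v'.$ Therefore:
$$K_c(vk)\overline{K_{c'}(v'k)}=K_c(vk_0)\overline{K_{c'}(v'k_0)}\,e(bj/q_1),\qquad b\equiv(c'-c)\bar k_0\pmod{q_1}.$$
Call a triple $(k_0,c,c')$ {\sl active} if $K_c(vk_0)K_{c'}(v'k_0)\not=0.$ We claim that no active triple has $b\equiv0,$ and that each class $b$ comes from $O(B)$ active triples.

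Take an active triple, and set $u\equiv c'\bar c$ and $z\equiv c\bar k_0$ modulo $q_1.$ Then $b\equiv(u-1)z.$ By (\ref{support}):
$$u^{mw}v^w\equiv v'^w\pmod{q_1}.$$
So there are $O(1)$ possibilities for $u.$ Moreover $\gcd(u-1,q_1)$ divides the non-zero integer $v'^w-v^w,$ and is therefore at most $B<q_1.$ Since $z$ is invertible, this shows that $b\not\equiv0.$ It also shows that $b$ and $u$ leave at most $B$ possibilities for $z.$ Substituting $c\equiv zk_0$ in (\ref{support}), we get:
$$(Nz^m)^w\,k_0^{(m-1)w}\equiv v^w\pmod{q_1}.$$
By (\ref{roots}), and since $q_2/q_1$ is bounded, there are $O(1)$ possibilities for $k_0$ once $z$ is known. Finally, $k_0,$ $z$ and $u$ determine $c$ and $c'.$ This proves the claim.

For a given triple, $j$ runs through an interval, and the sum of $e(bj/q_1)$ over this interval has modulus at most $\|b/q_1\|^{-1}.$ By (\ref{Kc}) and the claim, the sum in ii) is:
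$$\ll B\sum_{b=1}^{q_1-1}\|b/q_1\|^{-1}\ll B\,q_1\log q.$$
Since $q_1\leq q^{1/2},$ this proves ii).\fin

\section{Sums of coefficients}

We use the following case of Shiu's theorem \cite{SHI}. Let $g$ be a multiplicative function with $0\leq g\leq d_m^2.$ Then, for $x\geq2,$ $1\leq M\leq x^{2/3}$ and $b$ prime to $M:$
\begin{equation}\label{shiu}
\sum_{k\leq x,\ k\equiv b\ ({\rm mod}\ M)}g(k)\ll\frac{x}{\varphi(M)\log x}\exp\Big(\sum_{\ell\leq x}\frac{g(\ell)}{\ell}\Big),
\end{equation}
where the implied constant depends only on $m.$

\begin{Lemma}\label{means}
${}$\par
\noindent i) For $x>0,$ we have $\sum_{k\leq x}|a(k)|^2\ll x$ and $\sum_{k\leq x}|a(k)|\ll x.$\par
\noindent ii) If $q$ is admissible, $b$ is prime to $q$ and $x\geq q^{3/2},$ then:
$$\sum_{k\leq x,\ k\equiv b\ ({\rm mod}\ q)}|a(k)|\ll\frac xq.$$
\end{Lemma}
\pf Let $\Sigma$ be the set of primes at which $\pi$ ramifies. The partial Rankin--Selberg $L$-function $L^\Sigma(u,\pi\times\tilde\pi)$ has a simple pole at $u=1$ \cite{JS1}. Its logarithm is a Dirichlet series with non-negative coefficients, and the coefficient at a prime $\ell\notin\Sigma$ is $|a(\ell)|^2.$ Thus, for $1<u\leq3:$
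$$\sum_\ell|a(\ell)|^2\ell^{-u}\leq\log\frac1{u-1}+O(1).$$
For $x\geq2,$ take $u=1+1/\log x.$ Since $|a(\ell)|\leq m$ and $\ell^{-1}-\ell^{-u}\leq\log\ell/(\ell\log x),$ we get:
$$\sum_{\ell\leq x}\frac{|a(\ell)|^2}{\ell}\leq\log\log x+O(1).$$
The same bound holds for $\sum_{\ell\leq x}|a(\ell)|/\ell,$ because $2|a(\ell)|\leq1+|a(\ell)|^2.$ Now apply (\ref{shiu}) to $|a|^2$ and to $|a|.$\fin

Let $K$ be the function attached to a packet modulo $q,$ and set:
$$S(x)=\sum_{k\leq x}\overline{a(k)}\,K(rk).$$

\begin{Theorem}\label{cancel}
We have $S(x)\ll x$ for all $x>0,$ and $S(x)\ll\eta x$ for $x\geq q^{2/3}.$
\end{Theorem}
\pf The first bound follows from Proposition \ref{dilates} i) and Lemma \ref{means} i). Suppose that $x\geq q^{2/3},$ and set:
$$z_1=\log q,\qquad z_2=q^{1/(10(w+1))}.$$
Let $\cL$ be the set of primes in $(z_1,z_2].$ For large $q,$ it is disjoint from $P.$ Let $\nu(k)$ be the number of primes of $\cL$ that divide $k.$

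By (\ref{shiu}), the number of $k\leq x$ with $\nu(k)=0$ is $\ll x\log z_1/\log z_2\ll\eta^2x.$ By the Cauchy--Schwarz inequality and Lemma \ref{means} i), these integers contribute $O(\eta x)$ to $S(x).$ The other integers contribute exactly:
$$\sum_{\ell\in\cL}\ \sum_{k\leq x/\ell}\frac{\overline{a(\ell k)}}{\nu(\ell k)}\,K(r\ell k).$$
If $\ell$ does not divide $k,$ then $a(\ell k)/\nu(\ell k)=a(\ell)a(k)/(\nu(k)+1).$ For the remaining terms, we factor out the exact power of $\ell$ dividing $k$ and use Lemma \ref{means} i):
$$\sum_{k\leq x/\ell,\ \ell\mid k}\big(|a(\ell k)|+|a(\ell)a(k)|\big)\ll\sum_{j\geq1}\big(d_m(\ell^{j+1})+m\,d_m(\ell^j)\big)\frac{x}{\ell^{j+1}}\ll\frac{x}{\ell^2}.$$
The sum of these errors over $\ell\in\cL$ is $O(x/z_1).$ Therefore:
$$S(x)=\sum_{k\geq1}\frac{\overline{a(k)}}{\nu(k)+1}\sum_{\ell\in\cL,\ \ell\leq x/k}\overline{a(\ell)}\,K(r\ell k)+O(\eta x).$$

Split $\cL$ into the sets $\cL_Z=\cL\cap(Z,2Z],$ where $Z=2^jz_1<z_2$ and $j\geq0.$ Let $S_Z$ be the part of the double sum with $\ell\in\cL_Z.$ Only $k\leq x/Z$ occurs in it. We apply the Cauchy--Schwarz inequality in $k,$ expand the square, and use $|a(\ell)|\leq m:$
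$$|S_Z|^2\ll\frac xZ\sum_{\ell,\ell'\in\cL_Z}\Big|\sum_{k\leq x/\max(\ell,\ell')}K(r\ell k)\overline{K(r\ell'k)}\Big|.$$
There are $O(Z)$ pairs with $\ell=\ell',$ and the inner sum is then $O(x/Z).$ For the $O(Z^2)$ other pairs, Proposition \ref{dilates} ii) applies, since $(rz_2)^w<q_1$ for large $q.$ Thus:
$$|S_Z|^2\ll\frac{x^2}{Z}+xZz_2^w\,q^{1/2}\log q.$$
We take square roots and sum over $Z.$ As $z_2^{w+1}=q^{1/10}$ and $x\geq q^{2/3},$ we obtain:
$$\sum_Z|S_Z|\ll xz_1^{-1/2}+\big(xq^{3/5}\log q\big)^{1/2}\ll x(\log q)^{-1/2}+xq^{-1/30}(\log q)^{1/2}.$$
This is $O(\eta x),$ as required.\fin

\section{Galois averages}

Fix a smooth function $h:[0,\infty)\rightarrow[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty).$ Its Mellin transform $\hat h(u)=\int_0^\infty h(y)y^{u-1}dy$ extends meromorphically to $\mathbb C.$ Its only pole is a simple pole at $u=0,$ of residue $1,$ and it decays rapidly in vertical strips. For $y>0,$ we set:
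$$V(y)=\frac1{2\pi i}\int_{{\rm Re}(u)=-2}G(s+u)\,\hat h(u)\,y^u\,du.$$
The line of integration can be moved to ${\rm Re}(u)=-A$ for any $A>\sigma-1/2.$ For such $A,$ we therefore have:
\begin{equation}\label{V}
|V(y)|+|yV'(y)|\ll_Ay^{-A}.
\end{equation}

\begin{Lemma}\label{afe}
Let $\chi$ belong to a packet modulo $q,$ and let $X,Y>0$ with $XY=Q.$ Then:
$$L(s,\pi\otimes\chi)=\sum_{k\geq1}\frac{a(k)\chi(k)}{k^s}\,h\Big(\frac kX\Big)-W(\chi)Q^{1/2-s}\sum_{k\geq1}\frac{\overline{a(k)}\bar\chi(k)}{k^{1-s}}\,V\Big(\frac kY\Big).$$
\end{Lemma}
\pf By Mellin inversion, the first sum equals:
$$\frac1{2\pi i}\int_{{\rm Re}(u)=2}L(s+u,\pi\otimes\chi)\,\hat h(u)X^u\,du.$$
Move the line to ${\rm Re}(u)=-2.$ The pole at $u=0$ gives $L(s,\pi\otimes\chi).$ On the new line, apply (\ref{fe}) and expand $L(1-s-u,\tilde\pi\otimes\bar\chi)$ into its absolutely convergent Dirichlet series.\fin

\begin{Proposition}\label{packet}
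Let $q$ be admissible and let $\cF$ be a packet modulo $q.$ Then:
$$\frac1{|\cF|}\sum_{\chi\in\cF}\bar\chi(r)L(s,\pi\otimes\chi)=\frac{a(r)}{r^s}+O\big(\eta^{2/(m+1)}\big).$$
\end{Proposition}
\pf We apply Lemma \ref{afe} with:
$$X=\eta\,q^{(m+1)/2},\qquad Y=N\eta^{-1}q^{(m-1)/2}.$$
For large $q,$ we have $X\geq q^{3/2}$ and $Y\geq q.$ The average is then $A_1-A_2,$ where $A_1$ and $A_2$ come from the two sums of the Lemma.

We begin with $A_1.$ The mean of $\chi(k)\bar\chi(r)$ over $\cF$ has modulus at most $1,$ and it vanishes unless $k^w\equiv r^w\pmod q.$ By (\ref{roots}), this congruence confines $k$ to $O(1)$ invertible classes modulo $q.$ The term $k=r$ gives $a(r)r^{-s}.$ If $q>r^w,$ every other positive solution satisfies $k\geq q^{1/w}.$

Since $\sigma\geq1/2,$ we have $|a(k)|k^{-\sigma}\ll k^{-2/5}.$ In each class, the terms with $q^{1/w}\leq k\leq q^{3/2}$ therefore contribute:
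$$\ll q^{-2/(5w)}+\sum_{1\leq j\leq q^{1/2}}(jq)^{-2/5}\ll q^{-2/(5w)}+q^{-1/10}.$$
For the terms with $q^{3/2}<k\leq X,$ we use $k^{-\sigma}\leq k^{-\sigma_0},$ and we apply Lemma \ref{means} ii) on dyadic intervals. As $1-\sigma_0=2/(m+1),$ these terms contribute:
$$\ll\frac{X^{1-\sigma_0}}{q}=\eta^{2/(m+1)}.$$
Hence $A_1=a(r)r^{-s}+O(\eta^{2/(m+1)}).$

By the definition of $K$ and partial summation:
\begin{align*}
A_2&=q^{-1/2}Q^{1/2-s}\sum_{k\geq1}\overline{a(k)}\,K(rk)\,k^{s-1}V(k/Y)\\
&=-q^{-1/2}Q^{1/2-s}\int_0^\infty S(x)\,\frac{d}{dx}\big(x^{s-1}V(x/Y)\big)\,dx.
\end{align*}
Set $x=Yy.$ We use (\ref{V}) with $A=\sigma-1/4$ for $y\leq1,$ and with $A=\sigma+1$ for $y\geq1.$ This gives:
$$A_2\ll q^{-1/2}Q^{1/2-\sigma}Y^\sigma\int_0^\infty\frac{|S(Yy)|}{Yy}\,\min(y^{-3/4},y^{-2})\,dy.$$
By Theorem \ref{cancel}, the quotient $|S(Yy)|/(Yy)$ is bounded, and it is $O(\eta)$ for $y\geq q^{-1/3}.$ So the integral is $\ll\eta+q^{-1/12}\ll\eta.$ Furthermore:
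$$q^{-1/2}Q^{1/2-\sigma}Y^\sigma=q^{-1/2}Q^{1/2}X^{-\sigma}\leq q^{-1/2}Q^{1/2}X^{-\sigma_0}=N^{1/2}\eta^{-\sigma_0}.$$
Thus $A_2\ll\eta^{1-\sigma_0}=\eta^{2/(m+1)}.$\fin

\begin{Theorem}\label{main}
Let $m\geq3,$ and let $\pi$ be a unitary cuspidal automorphic representation of $\GL_m(\mathbb A_{\mathbb Q}),$ tempered at every finite place. Let $\frac{m-1}{m+1}\leq{\rm Re}(s)<1,$ and let $r\geq1$ have no prime factor in $P.$ Then, for every orbit $\cO$ of sufficiently large conductor $f:$
$$\frac1{|\cO|}\sum_{\chi\in\cO}\bar\chi(r)L(s,\pi\otimes\chi)=\frac{a(r)}{r^s}+O\left(\Big(\frac{\log\log f}{\log f}\Big)^{1/(m+1)}\right).$$
The implied constant depends only on $\pi,$ $P,$ $s$ and $r.$
\end{Theorem}
\pf Set $w_0=2\prod_{p\in P}p(p-1)$ and $w=w_0^2.$ Let $\chi\in\cO.$ Since $\chi$ is primitive, its order is divisible by $p^{v_p(f)-1}$ for each odd $p$ dividing $f,$ and by $2^{v_2(f)-2}$ if $f$ is even. So the index of $\langle\chi\rangle$ in the group of characters modulo $f$ divides $w_0.$ For any character $\xi$ modulo $f,$ we therefore have $\chi\xi^w=\chi^{1+jw_0}$ for some integer $j.$ Every prime factor of $\varphi(f)$ divides $w_0,$ so this character is a Galois conjugate of $\chi.$ Hence $\cO$ is stable under multiplication by all the $\xi^w.$

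Let $P'$ be the set of $p\in P$ with $v_p(f)\geq n_0,$ and write $f=f_0q,$ where $q=\prod_{p\in P'}p^{v_p(f)}.$ Then $f_0$ is bounded, and $P'$ is non-empty for large $f.$ By the previous paragraph, $\cO$ is a disjoint union of sets $\psi\cF,$ where $\psi$ is primitive modulo $f_0$ and $\cF$ is a packet modulo $q.$

The representation $\pi\otimes\psi$ is tempered at every finite place, and its $r$th coefficient is $a(r)\psi(r).$ At the primes of $P',$ it is an unramified twist of $\pi.$ So $q$ is admissible for the pair $(\pi\otimes\psi,P').$ Only finitely many such pairs occur. By Proposition \ref{packet}, the mean of $\bar\chi(r)L(s,\pi\otimes\chi)$ over each set $\psi\cF$ is therefore $a(r)r^{-s}+O(\eta^{2/(m+1)}).$ Since $q\asymp f,$ this gives the result.\fin

\begin{Corollary}\label{cor}
${}$\par
\noindent i) Suppose that $m=3,$ and let $t\in\mathbb R.$ All but finitely many orbits contain a character $\chi$ such that $L(1/2+it,\pi\otimes\chi)\not=0.$\par
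\noindent ii) Let $g$ be a holomorphic newform of weight at least two without complex multiplication, and let $p$ be any prime. For every sufficiently large $n,$ the cyclotomic $\mathbb Z_p$-extension of $\mathbb Q$ has a character $\chi$ of order $p^n$ such that the $L$-function of ${\rm Sym}^2g\otimes\chi$ does not vanish at its central point.
\end{Corollary}
\pf For i), take $r=1$ in Theorem \ref{main}. For ii), the unitary representation attached to $g$ is tempered at every finite place, by theorems of Deligne and Carayol (\cite{DEL}, \cite{CAR}). Hence so is its symmetric square, which is cuspidal on $\GL_3(\mathbb A_{\mathbb Q})$ by \cite{GEL}. Apply i) with $P=\{p\}$ and $t=0.$\fin

\section{Other results}

In this section, $m=3$ and $s=1/2+it.$ We first count the non-vanishing twists in an orbit.

\begin{Theorem}\label{count}
Let $\epsilon>0.$ Every orbit of sufficiently large conductor $f$ contains at least $f^{1/2-\epsilon}$ characters $\chi$ such that $L(s,\pi\otimes\chi)\not=0.$
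\end{Theorem}
\pf By the proof of Theorem \ref{main}, it suffices to treat a packet $\cF$ modulo an admissible $q\asymp f.$ Let $0<\delta<1,$ and apply Lemma \ref{afe} with $X=Y=Q^{1/2}\asymp q^{3/2}.$ Up to a factor of modulus one, each of the two sums has the form $\sum b_k\chi(k)$ or $\sum b_k\bar\chi(k),$ with $b_k$ independent of $\chi\in\cF.$ The divisor bound and (\ref{V}), with $A=\delta$ and $A=2,$ give:
$$b_k\ll_\delta Y^\delta\,k^{-1/2}(1+k/Y)^{-1}.$$
For $1\leq c\leq q,$ the sum of $|b_k|$ over $k\equiv c\pmod q$ is thus $\ll_\delta Y^\delta(c^{-1/2}+Y^{1/2}/q).$ By the orthogonality of the characters modulo $q:$
$$\sum_{\chi\in\cF}|L(s,\pi\otimes\chi)|^2\ll_\delta qY^{2\delta}\Big(\log q+\frac Yq\Big)\ll q^{3/2+3\delta}.$$
On the other hand, $|\sum_{\chi\in\cF}L(s,\pi\otimes\chi)|\gg q$ by Proposition \ref{packet}. By the Cauchy--Schwarz inequality, the number of non-zero terms is $\gg_\delta q^{1/2-3\delta}.$ Take $\delta<\epsilon/3.$\fin

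Luo and Ramakrishnan \cite{LR} used twisted first moments to show that a newform is determined by its twisted central values. Nastasescu \cite{NAS} proved a statement of this kind for $\GL(3)$ to the right of the central point. Theorem \ref{main} gives it at the central point, in the following stronger form.

\begin{Theorem}\label{indep}
Let $\pi_1,\ldots,\pi_J$ be distinct unitary cuspidal automorphic representations of $\GL_3(\mathbb A_{\mathbb Q}),$ tempered at every finite place. For all but finitely many orbits $\cO,$ the vectors:
$$\big(L(s,\pi_j\otimes\chi)\big)_{\chi\in\cO},\qquad1\leq j\leq J,$$
are linearly independent over $\mathbb C.$
\end{Theorem}
\pf Suppose that infinitely many orbits carry a non-trivial linear relation. Normalize each relation so that its largest coefficient has modulus one. Along a subsequence, the coefficients converge to a non-zero vector $(c_1,\ldots,c_J).$ Let $a_j(k)$ be the coefficients of $L(z,\pi_j).$ Multiply the relations by $\bar\chi(r),$ average over $\cO,$ and apply Theorem \ref{main}. For every $r$ with no prime factor in $P,$ we get:
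$$\sum_{j=1}^Jc_ja_j(r)=0.$$

Consider all the non-trivial relations of this form that hold for the integers $r$ having no prime factor in some finite set $\Sigma,$ and choose one with the fewest non-zero coefficients. Taking $r=1$ shows that at least two of them are non-zero, say $c_1$ and $c_2.$ By strong multiplicity one \cite{JS1}, there is a power $k$ of a prime $\ell\notin\Sigma$ such that $a_1(k)\not=a_2(k).$ For all $r$ with no prime factor in $\Sigma\cup\{\ell\},$ multiplicativity gives:
$$\sum_{j=1}^Jc_j\big(a_j(k)-a_1(k)\big)a_j(r)=0.$$
This relation is non-trivial and has fewer non-zero coefficients, which is impossible.\fin

\end{document}
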